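\documentclass{amsart}

\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\LL{{\mathbb L}}
\def\Gm{{\mathbb G_m}}
\def\Ga{{\mathbb G_a}}

\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}

\def\fD{{\mathfrak D}}
\def\fM{{\mathfrak M}}
\def\ff{{\mathfrak f}}
\def\fk{{\mathfrak k}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}
\def\fu{{\mathfrak u}}
\def\fsl{{\mathfrak{sl}}}

\def\e{{\epsilon}}
\def\eop{{\check\epsilon}}
\def\yy{{\mathbf y}}
\def\SL{{\mathrm{SL}}}
\def\DR{{\mathrm{DR}}}
\def\MTM{{\mathsf{MTM}}}
\def\MEM{{\mathsf{MEM}}}

\newcommand\ad{\operatorname{ad}}
\newcommand\ev{\operatorname{ev}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Der{\operatorname{Der}}

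\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Mixed Tate Motives and the Automorphisms of Elliptic Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}

A recurring problem in the study of the category $\MTM$ of mixed Tate motives
over $\Z$ is to find a concrete object whose symmetry group is $\pi_1(\MTM)$.
The classical candidate is the tower of genus $0$ braid groups. Its symmetry
group is the Grothendieck--Teichm\"uller group \cite{drinfeld}, which equals
$\pi_1(\MTM)$ by Brown's theorem \cite{brown:mtm} and the recent proof of the
Deligne--Drinfeld conjecture \cite{openai,willwacher,hirose}. The decisive
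constraint is the pentagon equation, which lives on the surface $\cM_{0,5}$. A
curve would seem unable to supply such a constraint: the unipotent fundamental
group of $\cM_{0,4}$ is free, and so is the prounipotent radical of the
relative completion of $\pi_1(\cM_{1,1})=\SL_2(\Z)$.

The theory of universal mixed elliptic motives of Hain and Matsumoto \cite{hm}
singles out quotients of this relative completion whose radicals are not free.
Their relations come from cusp forms. In this paper we prove that these
relations can take the place of the pentagon equation.

Let $\fp$ be the Lie algebra of the unipotent completion of a free group of
rank $2$, the fundamental group of a punctured torus. Let $\cS$ be the Zariski
closure of $\SL_2(\Z)$ in $\Out\fp$. Let $\cI\cong\Ga$ be the Zariski closure of
the inertia group at the cusp, which is generated by a Dehn twist. By \cite{hm},
$\pi_1(\MTM)$ acts on $\cS$ and preserves $\cI$. The group $\cI$ acts on $\cS$
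by conjugation. Our main result says that the pair $(\cS,\cI)$ has no other
symmetries.

\begin{theorem}
\label{thm:main}
For every field $F$ of characteristic zero, the natural homomorphism
$$
\big(\pi_1(\MTM)\ltimes\cI\big)(F)\to
\{\alpha\in\Aut(\cS_F):\alpha(\cI_F)=\cI_F\}
$$
is an isomorphism.
\end{theorem}

The automorphisms on the right are those of the group scheme $\cS$ by itself.
They are not assumed to extend to $\fp$, or to any moduli space of dimension
greater than $1$. So the tannakian category $\MTM$, and its action on $\cS$, can
be recovered from one completion of $\SL_2(\Z)$ together with its cusp. The same
is true of the torsor of motivic periods, whose coordinate ring is generated by
the motivic multiple zeta values and $(2\pi i)^{\pm1}$
(Corollary~\ref{cor:periods}).

\bigskip

Here is the infinitesimal picture. The graded Lie algebra $\fs$ of $\cS$ is
generated by $\fsl_2$ and by Tsunogai's derivations $\e_4,\e_6,\dots$ of the free
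Lie algebra $\LL(A,T)$, one for each Eisenstein series \cite{tsunogai}. Up to a
central term, the logarithm of the Dehn twist is
$$
N=\sum_{n\ge0}(2n-1)\frac{B_{2n}}{(2n)!}\,\e_{2n}.
$$
We show that the derivations of the completion of $\fs$ that kill it are spanned
(topologically) by $\ad N$ and a free Lie algebra with one generator in each odd
degree $\ge3$ (Theorem~\ref{thm:lie}). The proof has two independent halves.

The first is a rigidity theorem (Theorem~\ref{thm:rigid}). Pollack
\cite{pollack} showed that each period polynomial gives a quadratic relation
among the $\e_{2n}$. We prove that an $\fsl_2$-equivariant first order
deformation of the $\e_{2n}$, of positive degree, that preserves these relations
is a conjugation. It follows that derivations of $\fs$ of positive degree extend
to $\LL(A,T)$. The argument is analytic and uses cusp forms of all large weights
at once. In large weight there are period polynomials extremely close to
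$\cos(2\pi l x/y)y^{2n}-\cos(2\pi l y/x)x^{2n}$. This forces the generating
series of a deformation, at first only formal, to converge and to be a rational
function. Its residues assemble into the conjugating derivation.

The second half (Theorem~\ref{thm:pentagon}) shows that a derivation of $\fp$ of
degree $\ge2$ which commutes with $N$ and normalizes $\fs$ produces a solution of
the pentagon equation. For this we extend the derivation to a torus with two
punctures and then degenerate to the nodal cubic. The Deligne--Drinfeld theorem
is used only at the end, to count these solutions.

The group $\cS$ is the image in $\Out\fp$ of the geometric fundamental group of
the category $\MEM_1$ of universal mixed elliptic motives. We do not decide
whether these two groups are equal, which is a question of Hain and Matsumoto.
Corollary~\ref{cor:mem} records what we can prove for the larger group. Nor do
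we remove the condition on $\cI$.

There are three parts. Part~\ref{part:setup} collects the results that we quote
and sets up a calculus of rational functions. Part~\ref{part:rigid} proves the
rigidity theorem. Part~\ref{part:pentagon} derives the pentagon equation and
proves Theorem~\ref{thm:main}.

\subsection{History}

Brown \cite{brown:mmv} introduced a group of inertia preserving automorphisms of
the relative completion of $\SL_2(\Z)$ as a genus $1$ counterpart of the
Grothendieck--Teichm\"uller group. He noted that the action on $\fp$ imposes
further constraints, but did not pursue them. Hain and Matsumoto
\cite[\S\S27, 29]{hm} proved that a motivic derivation of $\fp$ commutes with $N$
and is geometric except in one bidegree. Dorigoni et al.\ \cite{dorigoni} used
these properties for explicit computation. Theorem~\ref{thm:pentagon} proves the
converse.

The descriptions of the Grothendieck--Teichm\"uller group as an automorphism
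group that we know of start in modular dimension $2$. Examples are those of Ihara
\cite{ihara}, Harbater--Schneps \cite{hs} and Enriquez--Furusho \cite{ef}, and the
theorem of Minamide and Nakamura \cite{mn} on profinite braid groups, which covers
$\cM_{1,2}$. Enriquez's elliptic version \cite{enriquez} has the pentagon
equation built into its definition.

Several of our tools are borrowed. The description of derivations by rational
functions comes from \'Ecalle \cite{ecalle}, Brown \cite{brown:depth3} and
Baumard--Schneps \cite{bs}. The Bernoulli period polynomials in
Section~\ref{sec:periods} are those of Kohnen and Zagier \cite{kz}. The idea of
comparing period polynomials with trigonometric functions appears in \cite{cfi}.
Lemmas~\ref{lem:geometric} and \ref{lem:nodal} are forms of results of
Calaque--Enriquez--Etingof \cite{cee} and Enriquez \cite{enriquez}; we prove them
in order to fix signs. The centralizer argument in Section~\ref{sec:pentagon} is
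in the style of \cite{ihara}.

\section{Notation and Conventions}

\subsection{Gradings}

Vector spaces are over $\Q$ unless we say otherwise. Set $L=\LL(A,T)$ and
$\theta=[T,A]$. Let $U=\Q\langle A,T\rangle$ be the enveloping algebra of $L$, and
let $\fD$ be the Lie algebra of derivations of $L$ that kill $\theta$. All of
these are bigraded, with $A$ of bidegree $(1,0)$ and $T$ of bidegree $(0,1)$. The
word {\em degree} means the degree in $A$. For a bigraded space $W$, set
$$
\widehat W_d=\prod_{d'}W_{d,d'},\qquad
\widehat W=\bigoplus_d\widehat W_d,\qquad
\overline W=\prod_d\widehat W_d.
$$
Derivations of completed algebras are assumed to be continuous.

\subsection{Free Lie algebras}
\label{sec:pbw}

In a free Lie algebra $\ff$, the centralizer of a free generator is the line that
it spans. The Poincar\'e--Birkhoff--Witt theorem gives a functorial projection
$\varpi:U\ff\to\ff$ that commutes with all derivations of $\ff$ and kills
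$\gamma^m$ for $\gamma\in\ff$ and $m\ge2$. In particular,
$\varpi[a,\gamma]=[\varpi a,\gamma]$. So if $D$ is a derivation of $U\ff$, then
$\varpi D|_\ff$ is a derivation of $\ff$. The map $D\mapsto\varpi D|_\ff$ commutes
with taking the bracket with a derivation of $\ff$.

\subsection{Even polynomials}
\label{sec:vandermonde}

Set $V=x^2\Q[x^2]$ and write $\ev_u$ for evaluation at $u$. If $u_1,\dots,u_s$
have distinct non-zero squares, then the $\ev_{u_i}$ are linearly independent on
$V$.

\subsection{Polygons}

An {\em $n$-gon} is a cyclically ordered $n$-tuple of complex numbers or
indeterminates, called its vertices. A {\em side} is a pair $e=(p,q)$ of
consecutive vertices, and we set $u_e=p-q$. Deleting the vertex $p$ from $Y$ gives
the polygon $Y\setminus p$. A polygon is {\em generic} if its vertices are
algebraically independent over $\Q$. In that case the only $\Q$-linear relation
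among its sides is $\sum_e u_e=0$.

\part{The Monodromy Group}
\label{part:setup}

\section{Review of Known Results}

For $n\ge0$, let $\e_{2n}$ be the element of $\fD$ of bidegree $(1,2n-1)$ with
$\e_{2n}(T)=-\ad_T^{2n}A$. The derivations $\e_0=-A\,\partial/\partial T$ and
$\eop_0=-T\,\partial/\partial A$ generate a copy of $\fsl_2$. An element of
bidegree $(d,d')$ has $\fsl_2$-weight $d'-d$. For $n\ge1$, $\e_{2n}$ is a highest
weight vector. The derivation $\e_2=\ad\theta$ is central in $\fD$.

Let $\fs=\fsl_2\ltimes\fu$ be the Lie algebra generated by $\fsl_2$ and the
$\e_{2n}$ with $n\ge2$. Its radical $\fu$ lives in degrees $\ge1$. With $N$ as in
the introduction, set $N_1=N-\e_2/12\in\widehat\fs_1$.

The de~Rham form of $\pi_1(\MTM)$ is $\Gm\ltimes\cK$, where $\cK$ is prounipotent.
The graded Lie algebra $\fk$ of $\cK$ is free, with one generator in each odd
degree $\ge3$. We need two facts about it. The first is contained in
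\cite[\S\S10, 22, 23, 25, 27]{hm}, which builds on \cite{hain:kzb}. The
injectivity statement in it is Brown's theorem \cite{brown:mtm}.

\begin{theorem}[Hain--Matsumoto, Brown]
\label{thm:hm}
The groups $\cI\subset\cS$ are the Betti realizations of affine groups in $\MTM$.
The de~Rham realization of $\cS$ is an extension of $\SL_2$ by a prounipotent
group and has Lie algebra $\overline\fs$. That of $\cI$ has Lie algebra $\Q N_1$.
The group $\Gm$ acts through the grading by degree. The group $\cK$ acts through
an injective graded homomorphism $\fk\to\widehat\fD$ whose image commutes with $N$
and normalizes $\widehat\fs$.
\end{theorem}

We identify $\fk$ with its image. Let $\ft_4$ be the Lie algebra generated by
$t_{ij}=t_{ji}$, where $0\le i\ne j\le3$, with relations
$[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. The {\em pentagon
equation} for a Lie polynomial $\psi$ in two variables is
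\begin{multline}
\label{eqn:pentagon}
\psi(t_{01},t_{12}+t_{13})+\psi(t_{02}+t_{12},t_{23})\\
=\psi(t_{12},t_{23})+\psi(t_{01}+t_{02},t_{13}+t_{23})+\psi(t_{01},t_{12}).
\end{multline}
By Furusho \cite{furusho}, its homogeneous solutions of total degree $\ge3$ lie in
the Grothendieck--Teichm\"uller Lie algebra. The second fact is therefore the
upper bound in the Deligne--Drinfeld conjecture, proved in \cite{openai}. See also
\cite[Thm.~1.1]{willwacher}.

\begin{theorem}[Furusho, OpenAI]
\label{thm:dd}
For $d\ge3$, the solutions of (\ref{eqn:pentagon}) of total degree $d$ form a
space of dimension at most $\dim\fk_d$.
\end{theorem}

\section{Derivations as Functions of Polygons}
\label{sec:calculus}

\subsection{Rational coefficients}

Let $\Xi$ be a finite alphabet. Write the monomial
$T^{n_0}\xi_1T^{n_1}\cdots\xi_mT^{n_m}$ of $\Q\langle T,\Xi\rangle$ as
$y_0^{n_0}\cdots y_m^{n_m}\,\xi_1\cdots\xi_m$. Allowing the coefficient of a word
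of length $m$ to be any element of $\Q(y_0,\dots,y_m)$ gives an algebra
$\cR(\Xi)$. To multiply, one concatenates words and identifies the last variable
of the first factor with the first variable of the second. In length $m$, $\ad_T$
is multiplication by $y_0-y_m$. So it is invertible when $m>0$.

Any choice of elements $D\xi$ of positive length, one for each $\xi\in\Xi$, defines
a derivation $D$ of $\cR(\Xi)$ that kills $T$. It substitutes $D\xi_i$ for each
letter $\xi_i$ in turn, identifying the first and last variables of $D\xi_i$ with
$y_{i-1}$ and $y_i$. We call such derivations {\em reduced}. They form a Lie
algebra.

Embed $U$ in $\cR(\theta)$ by $A\mapsto\ad_T^{-1}\theta$. In degree $m$, the image
consists of the functions that become polynomial when multiplied by
$\prod_{i=1}^m(y_{i-1}-y_i)$. If $\delta$ is a derivation of $U$ of degree $m\ge1$,
there is a unique $f_\delta$ of length $m$ with $\delta T=[f_\delta,T]$. Then
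\begin{equation}
\label{eqn:reduced}
\delta=\delta'+\ad f_\delta,
\end{equation}
where $\delta'$ is the reduced derivation with
$\delta'\theta=\delta\theta+[\theta,f_\delta]$. Indeed, the two sides agree on $T$
and $\theta$, and hence on $A$. The map $\delta\mapsto\delta'$ preserves brackets,
and
\begin{equation}
\label{eqn:fbracket}
f_{[\delta_1,\delta_2]}=\delta_1'f_{\delta_2}-\delta_2'f_{\delta_1}
+[f_{\delta_1},f_{\delta_2}].
\end{equation}

\begin{lemma}
\label{lem:polygons}
A derivation $\delta$ of $U$ of degree $m\ge1$ that kills $\theta$ is determined by
$f_\delta$, and $f_\delta$ is cyclically invariant. So $f_\delta$ is a function of
an $(m+1)$-gon. When $m\ge2$, the functions that occur are exactly those $f$ for
which $f\prod_eu_e$ is a polynomial.
\end{lemma}

\begin{proof}
For any $f$ of length $m$, define $\delta$ on $\cR(\theta)$ by (\ref{eqn:reduced})
and $\delta'\theta=[\theta,f]$. Then $\delta T=(y_m-y_0)f$ and
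$$
\delta A=\frac1{y_0-y_{m+1}}\bigg(
\frac{y_0-y_m}{y_m-y_{m+1}}\,f(y_0,\dots,y_m)
-\frac{y_1-y_{m+1}}{y_0-y_1}\,f(y_1,\dots,y_{m+1})\bigg).
$$
We have $\delta T\in U$ if and only if $f\prod_eu_e$ is a polynomial. When this
holds, $\delta A\in U$ if and only if the expression in parentheses vanishes at
$y_{m+1}=y_0$. This is cyclic invariance.
\end{proof}

\subsection{The quadratic relations}

For $\sigma=\sum c_nx^{2n}\in V$, set $\e_\sigma=\sum c_n\e_{2n+2}$. Its function is
$\sigma(y_0-y_1)$. Suppose that $\delta$ is as in Lemma~\ref{lem:polygons}.
Expanding (\ref{eqn:fbracket}) gives, for every $(m+2)$-gon $Y$,
\begin{equation}
\label{eqn:action}
f_{[\e_\sigma,\delta]}(Y)=\sum_{e=(p,q)}\sigma(u_e)
\big(f_\delta(Y\setminus p)-f_\delta(Y\setminus q)\big).
\end{equation}
The side $(y_{m+1},y_0)$ comes from the middle term of (\ref{eqn:fbracket}), and the
remaining sides come from the other two terms.

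Let $R\subset V\otimes V=x^2y^2\Q[x^2,y^2]$ be the space of {\em period
polynomials}, that is, of solutions of
$$
P(x,y)+P(y,x)=0,\qquad P(x,y)+P(y,z)+P(z,x)=0\quad(x+y+z=0).
$$

\begin{corollary}
\label{cor:basic}
\begin{enumerate}
\item (Pollack) If $\sum_j\sigma_j\otimes\tau_j\in R$, then
$\sum_j[\e_{\sigma_j},\e_{\tau_j}]=0$.
\item An element of $\widehat\fD$ of positive degree that commutes with all
$\e_\sigma$ is a multiple of $\e_2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is (\ref{eqn:action}) for a triangle. For the second we may
assume that the element $\delta$ is bihomogeneous, of degree $m$. By
(\ref{eqn:action}) and \S\ref{sec:vandermonde}, $f_\delta$ is constant. So $\delta$
is a multiple of $\ad\theta^m$. Applying $\varpi$ shows that it vanishes if $m\ge2$.
\end{proof}

\part{Rigidity}
\label{part:rigid}

In this part we show that the relations in Corollary~\ref{cor:basic} determine the
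$\e_{2n}$ to first order. By (\ref{eqn:action}), the linearized relations say that
a certain tensor of finite rank is orthogonal to $R$. We begin by studying such
tensors.

\section{Period Polynomials of Large Weight}
\label{sec:periods}

Let $R_n$ be the part of $R\otimes\C$ of total degree $2n$. Let $\cT$ be the space
of polynomials in $\cos2\pi x$ that vanish at $x=0$. Write $\|\cdot\|$ for the sum
of the absolute values of the coefficients of a power series. For an even power
series $\varphi=\sum\varphi_jx^{2j}$, set
$$
\Pi_n(\varphi)=\sum_{j=1}^{n-1}\varphi_j
\big(x^{2j}y^{2n-2j}-y^{2j}x^{2n-2j}\big).
$$

\begin{lemma}
\label{lem:approx}
For every $\varphi\in\cT$ and every $\eta>0$ there are $P_n\in R_n$ such that
$\|P_n-\Pi_n(\varphi)\|=O(\eta^n)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
For $b\ge1$, set $\beta_b(x)=B_{2b}(x)/b+x^{2b-1}$, where $B_{2b}(x)$ is the
Bernoulli polynomial. It is even and satisfies
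$\beta_b(x+1)-\beta_b(x)=(x+1)^{2b-1}+x^{2b-1}$. Suppose that $a+b=n+1$, and set
$$
H(x,y)=x^{2n}(\beta_a+\beta_b)(y/x),\qquad
g(x,y)=x^{2a-1}y^{2b-1}+x^{2b-1}y^{2a-1}.
$$
When $x+y+z=0$, we have $H(x,y)-H(x,z)=g(x,z)-g(x,y)$. Since $g$ is symmetric,
summing cyclically shows that $H(x,y)-H(y,x)$ satisfies the three term relation. So
does $x^{2n}-y^{2n}$. Therefore $\Pi_n(\beta_a+\beta_b)\in R_n$.

Euler's formula for $\zeta(2s)$ gives
$$
\beta_b(x)=\kappa_b\sum_{j=0}^b\zeta(2b-2j)\frac{(2\pi ix)^{2j}}{(2j)!},
\qquad|\kappa_b|=\frac{2\,(2b)!}{b\,(2\pi)^{2b}}.
$$
Fix $M\ge1$. For all integers $s\ge0$ we have
$|\zeta(2s)-\sum_{l\le M}l^{-2s}|\le(M+1)M^{-2s}$. Since $\kappa_b$ grows faster
than any exponential, for $1\le a\le M$ and $b=n+1-a$ we get
$$
\Big\|\kappa_b^{-1}(\beta_a+\beta_b)-\sum_{l=1}^Ml^{2a-2n-2}\cos2\pi lx\Big\|
=O(M^{-2n}).
$$
The matrix $(l^{2a})_{a,l\le M}$ is invertible and
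$\|\Pi_n(\varphi)\|\le2\|\varphi\|$. So for each $l\le M$, the distance from
$\Pi_n(\cos2\pi lx)$ to $R_n$ is $O\big((l/M)^{2n}\big)$. Now take $M$ large.
\end{proof}

The {\em generating series} of a linear form $\mu$ on $V\otimes\C$ is
$\sum_{n\ge1}\mu(x^{2n})z^{2n}$. That of $\ev_u$ is $u^2z^2/(1-u^2z^2)$. If the
series converges near $0$, then $\mu$ can be applied term by term to any even entire
function that vanishes at $0$.

\begin{proposition}
\label{prop:finite_rank}
Let $u_1,\dots,u_s\in\C$ have distinct non-zero squares. Let $\mu_1,\dots,\mu_s$ be
linear forms on $V\otimes\C$, with generating series $G_1,\dots,G_s$, such that
$$
\sum_i\mu_i\big(P(u_i,\cdot)\big)=0\quad\text{for all }P\in R.
$$
\begin{enumerate}
\item Each $G_i$ converges near $0$ and continues meromorphically to $\C$.
\item For each $\varphi\in\cT$, the following function of $z$ is entire:
\begin{equation}
\label{eqn:entire}
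\sum_i\varphi(u_iz)\,G_i(z)
-\sum_i\frac{u_i^2z^2}{1-u_i^2z^2}\,\mu_i\big(\varphi(zx)\big).
\end{equation}
\item Fix $i$ and $z_0$. Suppose that none of the numbers $u_iz_0$ and
$(u_i\pm u_j)z_0$, $j\ne i$, is an integer. Then $G_i$ has at most a simple pole at
$z_0$, and it is regular there unless $u_jz_0=\pm1$ for some $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove convergence. Since $R$ is graded, the hypothesis is preserved when
$u_i$ is multiplied by $\lambda$ and $\mu_i(x^{2n})$ by $\lambda^{2n}$. So in this
paragraph we may assume that $|u_i|\le1$. For $1\le a\le s$, choose an element of
$\cT$ of the form $x^{2a}+O(x^{2s+2})$. Apply Lemma~\ref{lem:approx} to these
elements and make a linear change close to the identity. For large $n$ this gives
$P_{a,n}\in R_n$, of bounded norm, with
$$
P_{a,n}\equiv x^{2a}y^{2n-2a}\bmod x^{2s+2}.
$$
The hypothesis, applied to $P_{a,n+a}$, gives
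$$
\Big|\sum_iu_i^{2a}\mu_i(x^{2n})\Big|\le C\max_{i,\ k<n}|\mu_i(x^{2k})|
\qquad(1\le a\le s)
$$
with $C$ independent of $n$. The matrix $(u_i^{2a})$ is invertible, so the
$\mu_i(x^{2n})$ grow at most exponentially.

The coefficient of $z^{2n}$ in (\ref{eqn:entire}) is
$\sum_i\mu_i\big(\Pi_n(\varphi)(u_i,\cdot)\big)$. By Lemma~\ref{lem:approx} and the
growth bound, it is $O(\eta^n)$ for every $\eta>0$. This proves (2).

Set $\xi_j(z)=\cos(2\pi u_jz)-1$ and apply (2) to $\varphi=(\cos2\pi x-1)^a$ for
$1\le a\le s$. Each $\sum_j\xi_j^aG_j$ continues to $\C$, with at most simple poles
at the points $\pm1/u_j$. By Lagrange interpolation,
$\xi_i\prod_{j\ne i}(\xi_i-\xi_j)\,G_i$ is a combination of these functions with
entire coefficients. This completes the proof of (1) and gives (3).
\end{proof}

\section{Rigidity of the Monodromy Representation}

\begin{theorem}
\label{thm:rigid}
Suppose that $d\ge1$. Let $c:V\to\fD$ be a linear map such that $c(x^{2n})$ has
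bidegree $(d+1,d+2n+1)$ and
$$
\sum_j[\e_{\sigma_j},c(\tau_j)]=0\quad\text{whenever}\quad
\sum_j\sigma_j\otimes\tau_j\in R.
$$
Then there is $\delta\in\fD_{d,d}$ with $c(\sigma)=[\e_\sigma,\delta]$ for all
$\sigma\in V$. If $d=1$, then $c=0$.
\end{theorem}

\begin{proof}
Set $m=d+1\ge2$. For a generic complex $(m+1)$-gon $Z$, define a linear form by
$c_Z(\sigma)=f_{c(\sigma)}(Z)$, and let $G_Z$ be its generating series. The function
$f_{c(x^{2n})}$ is homogeneous of degree $2n$. So $G_{\lambda Z}(z)=G_Z(\lambda z)$
for $\lambda\in\Q^\times$. It is also invariant under translation of the vertices,
because $c(x^{2n})(T)$ is a Lie polynomial of positive degree.

Let $Y$ be a generic $(m+2)$-gon. For each side $e=(p,q)$, set
$\mu_e=c_{Y\setminus p}-c_{Y\setminus q}$. By (\ref{eqn:action}), the hypothesis says
that Proposition~\ref{prop:finite_rank} applies to the $u_e$ and $\mu_e$. Note that
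$Y\setminus p$ and $Y\setminus q$ differ by the replacement of one vertex.

\smallskip
\noindent{\em Step 1: $G_Z$ is meromorphic.}
Any two generic $(m+1)$-gons can be joined by a chain of such replacements, by
passing through a third whose vertices are algebraically independent of theirs. So
every difference $G_Z-G_{Z'}$ converges near $0$ and is meromorphic on $\C$. Taking
$Z'=Z/2$ shows that $G_Z$ converges near $0$. Taking $Z'=\lambda Z$ with
$\lambda\to0$ shows that it is meromorphic on $\C$.

\smallskip
\noindent{\em Step 2: the poles of $G_Z$.}
Fix $z_0\ne0$. Choose $Z^\ast$ with vertices algebraically independent over the field
generated by $z_0$ and the vertices of $Z$. After scaling $Z^\ast$ by a small rational
number, we may assume that $G_{Z^\ast}$ is regular at $z_0$. We replace the vertices
of $Z$ by those of $Z^\ast$, one at a time.

At each stage, at most one side has $u_ez_0\in\Z$, since no two sides are proportional
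over $\Q$. So the vertex $p$ that is to be replaced has a neighbour $q$ with
$(p-q)z_0\notin\Z$. Insert the new vertex $p^\ast$ between $p$ and $q$. The side
joining $p$ and $p^\ast$ then satisfies the hypothesis of
Proposition~\ref{prop:finite_rank}(3). Indeed, one of the numbers listed there is
$\pm(p-q)z_0$ and all the others involve $p^\ast$. Moreover, a side with
$u_ez_0=\pm1$ can only be a side of $Z$. It follows that $G_Z$ has at most a simple
pole at $z_0$, and none unless $z_0=\pm1/u_e$ for a side $e$ of $Z$.

Call a linear form {\em negligible} if its generating series is entire. We have shown
that there is a unique decomposition
\begin{equation}
\label{eqn:decomp}
c_Z=\sum_er_e(Z)\ev_{u_e}+\nu_Z
\end{equation}
with $\nu_Z$ negligible. If $Z=(p,q,\yy)$ and $e=(p,q)$, we write
$r_e(Z)=r(p,q;\yy)$.

\smallskip
\noindent{\em Step 3: the residues.}
Fix a generic $(m+2)$-gon $Y$ and a side $e=(p,q)$, and set
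$\nu=\nu_{Y\setminus p}-\nu_{Y\setminus q}$. Each side of $Y\setminus p$ or
$Y\setminus q$ is congruent modulo $\Z u_e$ to $u_{e'}$ for a unique side $e'\ne e$ of
$Y$. Let $b_{e'}$ be the sum of the coefficients in $\mu_e$ of the evaluations at sides
congruent to $u_{e'}$. Let $a_{e'}$ be the coefficient of $\ev_{u_e}$ in $\mu_{e'}$.
The function (\ref{eqn:entire}) has no pole at $z=1/u_e$. Since $\varphi$ has period
$1$, this says that
$$
\nu\big(\varphi(x/u_e)\big)=\sum_{e'\ne e}(a_{e'}-b_{e'})\,\varphi(u_{e'}/u_e)
\qquad(\varphi\in\cT).
$$
Take $\varphi=\xi^k$, where $\xi=\cos2\pi x-1$. On every disk about $0$, a negligible
form is bounded by a constant times the supremum norm. So the left side is $O(\eta^k)$
for every $\eta>0$. Since $Y$ is generic and has at least four sides, the numbers
$\xi(u_{e'}/u_e)$ are distinct and non-zero. Hence $a_{e'}=b_{e'}$ for all $e'$, and
$\nu$ kills every power of $\xi(x/u_e)$. Near $0$, each $x^{2n}$ is a convergent power
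series in $\xi(x/u_e)$. So $\nu=0$.

Thus $\nu_Z$ does not depend on $Z$. Comparing $Z$ with $Z/2$ shows that it vanishes.
Solving (\ref{eqn:decomp}) for its coefficients now shows that $r$ is a rational
function over $\Q$, invariant under translations and dilations. The equations
$a_{e'}=b_{e'}$ are therefore identities of rational functions. For $Y=(p,q,q',\yy)$
and $e'=(q,q')$ we obtain
\begin{equation}
\label{eqn:triangle}
r(p,q';\yy)=r(p,q;\yy)+r(q,q';\yy).
\end{equation}
For $Y=(p,q,\yy,p',q',\yy')$ and $e'=(p',q')$, where $\yy$ and $\yy'$ may be empty, we
obtain
\begin{multline}
\label{eqn:square}
r(p,q;\yy,p',\yy')+r(p',q';\yy',q,\yy)\\
=r(p',q';\yy',p,\yy)+r(p,q;\yy,q',\yy').
\end{multline}

\smallskip
\noindent{\em Step 4: integration.}
Regard $r(p,q;\yy)$ as the increment attached to replacing the vertex $p$ of the
$m$-gon $(p,\yy)$ by $q$. By (\ref{eqn:triangle}), successive replacements of one
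vertex add. By (\ref{eqn:square}), replacements of different vertices commute. Choose
rational numbers $a_1,\dots,a_m$ in general position and set
$$
f(q_1,\dots,q_m)=\sum_{i=1}^mr(a_i,q_i;a_{i+1},\dots,a_m,q_1,\dots,q_{i-1}).
$$
Then $r$ is the increment of $f$ in each variable. It follows that cyclic
permutations, translations and dilations change $f$ by constants. The algebraic group
that they generate has no non-trivial homomorphism to $\Ga$, so $f$ is invariant under
it. In particular, $f$ is a function of an $m$-gon and
\begin{equation}
\label{eqn:primitive}
r(p,q;\yy)=f(q,\yy)-f(p,\yy).
\end{equation}
If $m=2$, invariance forces $f$ to be constant, and so $c=0$.

Suppose that $m\ge3$. Let $Z=(p,q,\yy)$, with $\yy=(y_1,\dots,y_{m-1})$ and $e=(p,q)$.
Apply (\ref{eqn:decomp}) to $x^2\prod_{e'\ne e}(x^2-u_{e'}^2)$. By
Lemma~\ref{lem:polygons},
$$
r(p,q;\yy)\;u_e^3\prod_{e'\ne e}u_{e'}(u_e-u_{e'})(u_e+u_{e'})
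$$
is a polynomial. The only linear factors here that involve $q$ but not $p$ are $q-y_1$
and $y_{m-1}-q$. They are not proportional, and each occurs once. By
(\ref{eqn:primitive}), the only poles of $f(q,\yy)$ that involve $q$ are simple poles
along these two sides. By cyclic invariance and Lemma~\ref{lem:polygons}, $f$ is the
function of a derivation $\tilde\delta$ of $U$ that kills $\theta$. It has bidegree
$(d,d)$ because $f$ is homogeneous of degree $0$. Comparing (\ref{eqn:action}) with
(\ref{eqn:decomp}) gives $c(\sigma)=[\e_\sigma,\tilde\delta]$. Now take
$\delta=\varpi\tilde\delta|_L$.
\end{proof}

\begin{corollary}
\label{cor:extend}
If $d\ge1$, then every derivation $D$ of $\fs$ of bidegree $(d,d)$ that kills $\fsl_2$
is $\ad\delta$ for an $\fsl_2$-invariant $\delta\in\fD_{d,d}$.
\end{corollary}

\begin{proof}
Apply $D$ to the relations in Corollary~\ref{cor:basic}. Since period polynomials are
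antisymmetric, $c(\sigma)=D\e_\sigma$ satisfies the hypothesis of the theorem. So
$D\e_\sigma=[\delta,\e_\sigma]$ for some $\delta\in\fD_{d,d}$, which we take to be $0$ if
$d=1$. Both $\e_\sigma$ and $D\e_\sigma$ commute with $\eop_0$. Hence $[\eop_0,\delta]$
commutes with every $\e_\sigma$. It has bidegree $(d-1,d+1)$, so it vanishes by
Corollary~\ref{cor:basic}. Thus $\delta$ is a highest weight vector of weight $0$, and
$D=\ad\delta$ on generators.
\end{proof}

\part{From Genus $1$ to Genus $0$}
\label{part:pentagon}

We can now work with derivations of $L$. In this part we attach a Lie polynomial $\psi$
to each derivation that commutes with $N$, and we show that $\psi$ satisfies the
pentagon equation when the derivation normalizes $\widehat\fs$.

\section{Invariants of the Dehn Twist}

Set
$$
w=e^T,\qquad X=\frac{\ad_T}{e^{\ad_T}-1}\,A,\qquad X_n=w^nXw^{-n}\quad(n\in\Z).
$$
Then $X_1=X+\theta$. The elements $X$ and $\theta$ freely generate a Lie algebra
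$\fn\subset\widehat L$, which corresponds to the punctured nodal cubic
\cite[\S27]{hm}. We have
\begin{equation}
\label{eqn:N}
NX=0,\qquad Nw=wX.
\end{equation}
Indeed, the derivation defined by (\ref{eqn:N}) kills $\theta$ and takes $T$ to
$$
\frac{\ad_T^2}{(e^{\ad_T}-1)(1-e^{-\ad_T})}\,A=NT.
$$

Using $X$ as the letter, identify $\widehat U_m$ with $\Q[[y_0,\dots,y_m]]$. The
subalgebra $\cP=\Q\langle X,w^{\pm1}\rangle$ then consists of the Laurent polynomials in
the $w_i=e^{y_i}$.

\begin{lemma}
\label{lem:laurent}
If $G\in\widehat U_m$ and $NG\in\cP$, then $G\in\cP$.
\end{lemma}

\begin{proof}
The term of lowest order in $T$ of an element of $\ker N$ is killed by $\e_0$. So its
degree in $T$ is at most its degree in $A$. Thus $N$ has finite dimensional kernel on
$\widehat U_m$.

The operator $E=\sum w_i\,\partial/\partial w_i$ is the derivation $X\mapsto0$,
$w\mapsto w$, and so it commutes with $N$. Define $\partial G$ by
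$G=G|_{w_m=1}+(\partial G)(w-1)$. Since $N$ preserves $\widehat UX$ and
$Nw\in\widehat UX$, the operator $\partial$ also commutes with $N$. Both operators
preserve the Laurent polynomials with exponents in a given interval $[-k,k]$. Hence $G$
lies in a finite dimensional space $W\subset\widehat U_m$ that is stable under $E$ and
$\partial$.

Stability under $\partial$ implies that the Taylor coefficients in $w_m-1$ of the elements
of $W$ satisfy one linear recurrence over $\Q$. So these elements are rational in $w_m$,
with a common denominator in $\Q[w_m]$. But $E$ raises the order of a pole at any non-zero
value of $w_m$. Therefore $G$ is a Laurent polynomial in $w_m$. This settles the case
$m=0$.

If $m>0$, write $G=\sum_jG_jXw^j$, a finite sum with $G_j\in\widehat U_{m-1}$. The
coefficient of $Xw^j$ in $NG$ is
$$
NG_j+\sum_{i\ge1}G_{j+i}Xw^i\quad(j\ge0),\qquad
N(G_jw^{-1})w-\sum_{i\ge1}G_{j-i}Xw^{-i}\quad(j<0).
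$$
Induction on $m$ and descending induction on $|j|$ show that every $G_j$ lies in $\cP$.
\end{proof}

Lie elements of positive degree are killed by $E$, and the kernel of $E$ on $\cP$ is the
free associative algebra on the $X_n$. The $X_n$ are primitive. So a Lie element of
positive degree that lies in $\cP$ lies in the free Lie algebra on the $X_n$.

\begin{proposition}
\label{prop:kernel}
The kernel of $N$ on $\widehat L$ is $\fn$.
\end{proposition}

\begin{proof}
Suppose that $G\in\widehat L$ has positive degree and that $NG=0$. By
Lemma~\ref{lem:laurent}, $G$ is a Lie polynomial in the $X_n$. We have $NX_0=NX_1=0$ and
$$
NX_n=\begin{cases}
[X_1+\dots+X_{n-1},X_n]&n\ge2,\\
-[X_0+\dots+X_{n+1},X_n]&n\le-1.
\end{cases}
$$
Call $X_n$ {\em outer} if $n\ne0,1$. Suppose that $G$ contains a word $vX_nv'$ whose first
outer letter is $X_n$, with $n\ge2$. Choose it with $n$ as large as possible, and then with
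$v$ as long as possible. The operator $N$ inserts one letter next to an outer letter. By
the two maximality conditions, the word $vX_1X_nv'$ arises from a word of $G$ in only one
way, namely by inserting $X_1$ into $vX_nv'$. So it occurs in $NG$, a contradiction. The
same argument, with $X_0$ in place of $X_1$, excludes $n\le-1$. Hence
$G\in\LL(X_0,X_1)=\fn$.
\end{proof}

\begin{corollary}
\label{cor:psi}
Suppose that $\Delta\in\widehat\fD_d$ commutes with $N$. If $d=1$, then
$\Delta\in\Q N+\Q\e_2$. If $d=2$, then $\Delta=0$. If $d\ge3$, there is a unique Lie
polynomial $\psi$ of total degree $d$ with
$$
\Delta X=[\psi(X,\theta),X],
$$
and $\psi$ determines $\Delta$.
\end{corollary}

\begin{proof}
By the proposition, $\Delta X=\chi(X_0,X_1)$ for a Lie polynomial $\chi$ of total degree
$d+1$. The Lie element $b=(\Delta w)w^{-1}$ satisfies $Nb=w(\Delta X)w^{-1}\in\cP$. So it is
a Lie polynomial in the $X_n$. Since $\Delta\theta=0$, we have $\Delta X_1=\Delta X_0$, that
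is,
$$
\chi(X_0,X_1)-\chi(X_1,X_2)=[b,X_1].
$$
Setting $X_n=0$ for $n\ne1,2$ shows that $\chi(X_0,X_1)\in[\fn,X_0]$. This gives $\psi$.
Setting $X_n=0$ for $n\ne0,1$ shows that $\chi(X_0,X_1)\in[\fn,X_1]$. When $d=2$, these two
conditions force $\chi=0$. When $d=1$, we can make $\chi=0$ by subtracting a multiple of
$\e_2$. Finally, if $\chi=0$, then $b\in\Q X_1$, and $\Delta$ is a multiple of $N$.
\end{proof}

\section{Adding a Second Puncture}

\subsection{The point pushing action}

Let $Q=\LL(A,T,t)$, where $t$ has bidegree $(1,1)$, and set $t'=\theta-t$. Define a
homomorphism $\rho:L\to\Der Q$ by
\begin{align*}
\rho(T):&\quad T\mapsto0,\quad A\mapsto-t,\quad t\mapsto-[T,t],\\
\rho(A):&\quad T\mapsto t,\quad A\mapsto0,\quad t\mapsto-[A,t].
\end{align*}
Every $\rho(\gamma)$ kills $t'$ and takes $t$ into $[Q,t]$. It is zero modulo the ideal
$(t)$ and inner modulo the ideal $(t')$. All of this can be checked on $\rho(T)$ and
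$\rho(A)$. One also checks that $\rho(\theta)$ agrees with $\ad t$ on $L$, so that
$\rho(\theta)t=[t,t']$.

Extend each $\delta\in\fD$ to $Q$ by setting $\delta t=0$, and define
$$
\Omega_\delta(\gamma)=[\delta,\rho(\gamma)]-\rho(\delta\gamma)\qquad(\gamma\in L).
$$
This is a $1$-cocycle on $L$ with values in $\Der Q$, on which $L$ acts through $\rho$. If
$\Omega_\xi=0$, then
\begin{equation}
\label{eqn:equivariance}
\Omega_{[\xi,\delta]}(\gamma)=[\xi,\Omega_\delta(\gamma)]-\Omega_\delta(\xi\gamma).
\end{equation}

\subsection{Coloured polygons}
\label{sec:colours}

Embed $UQ$ in $\cR(t,t')$ by $A\mapsto\ad_T^{-1}(t+t')$. As in (\ref{eqn:reduced}), each
derivation $D$ of $UQ$ of positive degree has a reduced part $D'$. The derivation $\rho(T)$
is already reduced. Passing to reduced parts preserves brackets. It is injective on the
derivations that kill $t'$ and vanish modulo $(t)$, because an element of $\cR(t,t')$ that
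commutes with $t'$ is a polynomial in $t'$. This applies to the $\Omega_\delta(\gamma)$.

Consider the Lie algebra of reduced derivations of the form
$$
\phi:\quad t\mapsto[t,a],\qquad t'\mapsto[t',a'].
$$
Let $\fM$ be the ideal of those that vanish both modulo $(t)$ and modulo $(t')$. It is stable
under the bracket with $\rho(T)$. It contains $\rho(\gamma)'$ when $\gamma$ has positive
degree, and $\Omega_\delta(\gamma)'$ when $\delta$ has positive degree.

For $\phi\in\fM$ there is a unique choice of $a$ and $a'$ in which every word of $a$ contains
$t'$ and every word of $a'$ contains $t$. We record this pair as one function $F_\phi$ of
polygons $(y_0,\dots,y_m)$ whose sides are coloured by $t$ and $t'$, with both colours
occurring. The first $m$ sides spell a word. The value of $F_\phi$ is the coefficient of that
word in $a$ or in $a'$, according as the last side $e_0=(y_m,y_0)$ has colour $t$ or $t'$. For
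example, $F_{\rho(\theta)'}=1$ on $2$-gons.

Let $\lambda$ be the sum of the $u_e$ over the sides of colour $t'$. It is non-zero. The bracket
with $\rho(T)$ takes $a$ to $\rho(T)a+[T,a]$ and $a'$ to $\rho(T)a'$. Hence
\begin{equation}
\label{eqn:lambda}
F_{[\rho(T),\phi]}=\lambda F_\phi.
\end{equation}
The derivation $\e_\sigma'$ takes $t$ to $[t,s]$ and $t'$ to $[t',s]$, where
$s=\sigma(\ad_T)\theta$. So the bracket with $\e'_\sigma$ takes $a$ to
$\e_\sigma'a+[s,a]-\sigma(\ad_T)\phi(\theta)$, and likewise for $a'$. As in
(\ref{eqn:action}), this gives
\begin{equation}
\label{eqn:coloured}
F_{[\e'_\sigma,\phi]}(Y)=\sum_{e=(p,q)\ne e_0}\sigma(u_e)
\big(F_\phi(Y\setminus p)-F_\phi(Y\setminus q)\big)-\sigma(u_{e_0})\,\phi(\theta)_Y.
\end{equation}
In the term indexed by $e$, the side $e$ is contracted and the other sides keep their colours.
We set $F_\phi=0$ on polygons with only one colour. The function $\phi(\theta)_Y$ is the
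coefficient in $\phi(\theta)$ of the word spelled by $Y$.

\begin{lemma}
\label{lem:geometric}
If $\xi\in\fs$, then $\Omega_\xi=0$.
\end{lemma}

\begin{proof}
By (\ref{eqn:equivariance}) it suffices to check generators. The definition of $\rho$ is
$\fsl_2$-equivariant, so we may take $\xi=\e_\sigma$. Since
$\e_\sigma T=-\ad_T\sigma(\ad_T)\theta$, both $\rho(\e_\sigma T)'$ and $[\e_\sigma',\rho(T)]$
have the function $-\lambda\sigma(\lambda)$. So $\Omega_\xi(T)=0$. The description of
$\rho(\theta)$ above shows that $\Omega_\xi(\theta)=0$. The cocycle condition then gives
$[\rho(T),\Omega_\xi(A)]=0$, and $\Omega_\xi(A)=0$ by (\ref{eqn:lambda}).
\end{proof}

\begin{proposition}
\label{prop:extension}
Suppose that $\delta\in\fD$ has degree $d\ge2$ and that $[\e_\sigma,\delta]\in\fs$ for all
$\sigma\in V$. Then there are $\alpha,\beta\in\LL(t,t')$ of degree $d$, and a derivation
$\tilde\delta$ of $Q$, such that
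$$
\tilde\delta|_L=\delta+\ad\alpha,\qquad\tilde\delta t=[\beta,t],\qquad\tilde\delta t'=0,
$$
and $[\tilde\delta,\rho(\gamma)]=\rho(\delta\gamma)$ for all $\gamma\in L$.
\end{proposition}

\begin{proof}
Write $\Omega=\Omega_\delta$. By (\ref{eqn:lambda}) there is $\phi\in\fM$ with
$[\rho(T),\phi]=\Omega(T)'$. The cocycle
$$
\omega(\gamma)=\Omega(\gamma)'-[\rho(\gamma)',\phi]
$$
takes values in $\fM$ and vanishes on $T$. Lemma~\ref{lem:geometric} and
(\ref{eqn:equivariance}) give $\rho(\e_\sigma T)=[\e_\sigma,\rho(T)]$ and
$\Omega(\e_\sigma T)=[\e_\sigma,\Omega(T)]$. So, by the Jacobi identity,
$$
\omega(\e_\sigma T)=[\rho(T),[\e_\sigma',\phi]].
$$
Since $\omega(T)=0$, the left side has the function
$-\lambda\sigma(\lambda)F_{\omega(\theta)}$. Cancelling $\lambda$ gives
\begin{equation}
\label{eqn:key}
F_{[\e_\sigma',\phi]}+\sigma(\lambda)F_{\omega(\theta)}=0\qquad(\sigma\in V).
\end{equation}

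We have $\lambda=\pm u_e$ only when $e$ is the only side of its colour. For every other side
$e$, \S\ref{sec:vandermonde} shows that the coefficient of $\sigma(u_e)$ in
(\ref{eqn:coloured}) vanishes. Now any vertex of a polygon with both colours can be expanded
into a side of this kind. Hence $F_\phi$ does not depend on any vertex, which means that
$a,a'\in\Q\langle t,t'\rangle$. Every word of $\phi(\theta)=[t,a]+[t',a']$ contains both
letters, so the same argument applies to $e_0$ and gives $\phi(\theta)=0$. Then
(\ref{eqn:key}) gives $\omega(\theta)=0$. By (\ref{eqn:lambda}), $\omega(A)=0$. Thus
$\omega=0$.

The derivation $\phi$ kills $T$ and $\theta$, and hence $A$. So it preserves $UQ$. Set
$\phi_1=\phi+\ad a'$, which kills $t'$. The derivation $\Omega(\gamma)-[\rho(\gamma),\phi_1]$
kills $t'$, vanishes modulo $(t)$, and has reduced part $0$. So it is zero. In other words,
$[\delta+\phi_1,\rho(\gamma)]=\rho(\delta\gamma)$. By \S\ref{sec:pbw} we can take
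$\tilde\delta=\delta+\varpi\phi_1|_Q$, $\alpha=\varpi a'$ and $\beta=\varpi(a'-a)$.
\end{proof}

\section{The Pentagon Equation}
\label{sec:pentagon}

Let $\ft$ be the quotient of $\ft_4$ by the central element $\sum t_{ij}$. The two Lie algebras
agree in degrees $\ge2$. Forgetting the strand $1$, or the strand $3$, gives the standard
decompositions
\begin{equation}
\label{eqn:fibrations}
\ft=\LL(t_{01},t_{12},t_{13})\rtimes\LL(t_{02},t_{12}+t_{23})
=\LL(t_{03},t_{13},t_{23})\rtimes\LL(t_{01},t_{12}).
\end{equation}
The elements $X,t,t'$ of $\widehat Q$ generate a free Lie algebra $\fn'$, because their leading
terms $A,t,t'$ do.

\begin{lemma}
\label{lem:nodal}
The action of $\fn$ through $\rho$ preserves $\fn'$. There is an isomorphism
$\fn'\rtimes\fn\cong\ft$ that takes the generators $X,t,t'$ of $\fn'$ to $t_{01},t_{12},t_{13}$,
and the generators $X,\theta$ of $\fn$ to $t_{02},t_{12}+t_{23}$.
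\end{lemma}

\begin{proof}
The formulas for $\rho(\theta)$ agree with those for $\ad(t_{12}+t_{23})$, and $\rho(X)t'=0$. So
we have to show that $\rho(X)t=[t,X]$ and $\rho(X)X=[X,t]$.

By induction, $\rho(\ad_T^nA)$ takes $T$ to $(-\ad_T)^nt$ and $t$ to $[k_n,t]$, where $k_0=-A$ and
$$
k_{n+1}=\rho(T)k_n+[T,k_n]+(-\ad_T)^nt=(-\ad_T)^nt-\ad_T^nt'.
$$
Now $X=\sum B_n\ad_T^nA/n!$ and $\sum B_nk_n/n!=-X-t$. Therefore $\rho(X)w=wt$ and
$\rho(X)t=[t,X]$. Applying $\rho(X)$ to $wXw^{-1}=X+t+t'$ shows that $\rho(X)X+[t,X]$ commutes
with $w$. So it is zero.
\end{proof}

The implications from the first statement below to the other two are due to Hain and Matsumoto.

\begin{theorem}
\label{thm:pentagon}
Suppose that $d\ge2$ and that $\Delta\in\widehat\fD_d$ commutes with $N$. The following are
equivalent:
\begin{enumerate}
\item $\Delta\in\fk_d$;
\item $\Delta$ normalizes $\widehat\fs$;
\item every bihomogeneous component of $\Delta$, other than that of bidegree $(d,d)$, lies in
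$\fs$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:hm}, (1) implies (2). Taking the bracket with $[\e_0,\eop_0]$ shows that (2)
implies (3). By Corollary~\ref{cor:psi} we may assume that $d\ge3$. We will show that (3) implies
that $\psi$ satisfies the pentagon equation. Since $\psi$ determines $\Delta$,
Theorem~\ref{thm:dd} will then show that the space defined by (3) has dimension at most
$\dim\fk_d$. As it contains $\fk_d$, it equals $\fk_d$.

Write $\Delta=g+\delta$, where $g\in\widehat\fs$ and $\delta\in\fD_{d,d}$. Then
$[N_1,\delta]=-[N_1,g]\in\widehat\fs$. The Bernoulli numbers $B_{2n}$ are non-zero, so separating
bidegrees gives $[\e_\sigma,\delta]\in\fs$ for all $\sigma$. Let $\alpha,\beta,\tilde\delta$ be as
in Proposition~\ref{prop:extension}. By Lemma~\ref{lem:geometric}, the pair
$(g+\tilde\delta,\Delta)$ is a derivation of $\widehat Q\rtimes\widehat L$. It preserves
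$\fn'\rtimes\fn$. By Lemma~\ref{lem:nodal} it defines a derivation $\widetilde\Delta$ of $\ft$ that
induces $\Delta$ on the quotient $\fn$. For $j=0,2$ we have $\widetilde\Delta t_{1j}=[h_j,t_{1j}]$,
where
$$
h_0=\psi(t_{01},t_{12}+t_{13})+\alpha(t_{12},t_{13}),\qquad h_2=\beta(t_{12},t_{13}).
$$

Define two sections of $\ft\to\fn$ by
$$
s_0:(X,\theta)\mapsto(t_{02}+t_{12},\,t_{23}),\qquad
s_2:(X,\theta)\mapsto(t_{01}+t_{02},\,t_{13}+t_{23}).
$$
By (\ref{eqn:fibrations}), the centralizer of $t_{1j}$ is $\Q t_{1j}\oplus s_j(\fn)$. The
derivation $\widetilde\Delta-\ad h_j$ kills $t_{1j}$, so it preserves this centralizer. It raises
degrees and induces $\Delta$ on $\fn$, so it takes $s_j(X)$ to $s_j(\Delta X)$. Hence
$\widetilde\Delta$ agrees with $\ad(h_j+s_j\psi)$ on both $t_{1j}$ and $s_j(X)$. For both values of
$j$, the sum of these two elements is
$$
\tau=t_{01}+t_{02}+t_{12}=-(t_{03}+t_{13}+t_{23}).
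$$
Therefore $h_0+s_0\psi-h_2-s_2\psi$ commutes with $\tau$. By (\ref{eqn:fibrations}), the centralizer
of $\tau$ is $\Q\tau\oplus\LL(t_{01},t_{12})$. So there are Lie polynomials $\psi_1$ and $\psi_2$ of
total degree $d$ such that, in $\ft_4$,
\begin{multline*}
\psi(t_{01},t_{12}+t_{13})+\psi(t_{02}+t_{12},t_{23})-\psi(t_{01}+t_{02},t_{13}+t_{23})\\
=\psi_1(t_{01},t_{12})+\psi_2(t_{12},t_{13}).
\end{multline*}
Setting every $t_{i3}$ equal to $0$ gives $\psi_1(t_{01},t_{12})=\psi(t_{01},t_{12})$. Setting every
$t_{0i}$ equal to $0$ gives $\psi_2(t_{12},t_{13})=\psi(t_{12},t_{23})$. This is
(\ref{eqn:pentagon}).
\end{proof}

\section{The Automorphism Group}

We now combine the two halves of the argument.

\begin{theorem}
\label{thm:lie}
The adjoint action identifies $\Q N_1\oplus\prod_d\fk_d$ with the Lie algebra of derivations of
$\overline\fs$ that kill $N_1$.
\end{theorem}

\begin{proof}
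The action is faithful by Corollary~\ref{cor:basic}. Let $D$ be a derivation with $DN_1=0$. By
Whitehead's lemma there is $g=\sum g_d\in\overline\fs$ such that $D-\ad g$ kills $\fsl_2$. This
difference commutes with $\fsl_2$, so it is a sum of derivations $D_d$ of $\fs$ of bidegree $(d,d)$
that kill $\fsl_2$. Since $N_1$ has degree $1$, each $\ad g_d+D_d$ kills $N_1$.

Suppose that $d\le0$ and $d\ne-1$. Then $g_d\in\fs_{d,d}$, so $\ad g_d+D_d$ is bihomogeneous and
kills every component of $N_1$. Evaluating on $\e_0$ gives $g_d=0$, and evaluating on the other
$\e_{2n}$ gives $D_d=0$. When $d=-1$, we have $D_d\e_{2n}\in\fs_{0,2n-2}=0$ for $n\ge2$, and $g_d$ is
a multiple of $\eop_0$. Since $[\eop_0,N_1]\ne0$, both vanish.

If $d\ge1$, then $D_d=\ad\delta_d$ by Corollary~\ref{cor:extend}. The element $g_d+\delta_d$ of
$\widehat\fD_d$ commutes with $N$ and normalizes $\widehat\fs$. For $d=1$ it acts as a multiple of
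$N_1$, by Corollary~\ref{cor:psi}. For $d\ge2$ it lies in $\fk_d$, by Theorem~\ref{thm:pentagon}.
\end{proof}

The theorem remains true after extending scalars to a field $F$ of characteristic zero. To see this,
apply $\Q$-linear forms $F\to\Q$ to the coefficients of a derivation, and use the fact that each
$\fk_d$ is finite dimensional.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\pi_1(\MTM)$ is an extension of $\Gm$ by a prounipotent group, the Betti and de~Rham fiber
functors are isomorphic over $\Q$. So we may use de~Rham realizations. As $\cS$ is connected, an
automorphism $\alpha$ of $\cS_F$ is determined by its action on the Lie algebra. We omit $F$ from the
notation.

Suppose that $\alpha$ preserves $\cI$. After composing with an element of $\Gm$, we may assume that
$\alpha N_1=N_1$. The induced automorphism of $\overline\fs/\overline\fu=\fsl_2$ then fixes $\e_0$. So
it becomes trivial after we compose with an element of $\cI$.

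The abelianization of $\overline\fu$ is the product of the pairwise non-isomorphic simple
$\fsl_2$-modules generated by the $\e_{2n}$, $n\ge2$. So $\alpha$ acts on the $n$th of them by a scalar
$\lambda_n$. By Whitehead's lemma, the image of $\alpha\e_0-\e_0$ in the abelianization lies in the image
of $\ad\e_0$. A highest weight vector of a simple module does not lie in that image. So the equation
$\alpha N_1=N_1$ forces every $\lambda_n$ to be $1$.

It follows that $\alpha-1$ takes $\overline\fs$ into $\overline\fu$, and each term of the lower central
series of $\overline\fu$ into the next. So $\log\alpha$ converges to a derivation that kills $N_1$. By
Theorem~\ref{thm:lie}, $\alpha$ comes from $\cK\times\cI$. This proves surjectivity. An element of the
kernel fixes $N_1$, so it lies in $\cK\times\cI$, and it is trivial by the same theorem.
\end{proof}

Write $\cS^B$ and $\cS^\DR$ for the two realizations of $\cS$, and similarly for $\cI$. An equivariant map
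between torsors under the same group is bijective. So Theorem~\ref{thm:main} also describes the torsor of
motivic periods.

\begin{corollary}
\label{cor:periods}
Isomorphisms over $F$ between the Betti and de~Rham fiber functors of $\MTM$ correspond bijectively to
isomorphisms $\cS^B_F\to\cS^\DR_F$ that take $\cI^B_F$ to $\cI^\DR_F$, taken modulo conjugation by
$\cI^\DR(F)$. \qed
\end{corollary}

Finally, let $\cG=\pi_1^{\mathrm{geom}}(\MEM_1)$ be the geometric fundamental group of universal mixed
elliptic motives. It surjects onto $\cS$, and its inertia subgroup maps isomorphically onto $\cI$.

\begin{corollary}
\label{cor:mem}
Every automorphism of $\cG_F$ that preserves the inertia subgroup also preserves the kernel of
$\cG_F\to\cS_F$. It is, in a unique way, the product of an element of $(\pi_1(\MTM)\ltimes\cI)(F)$ and an
automorphism that induces the identity of $\cS_F$.
\end{corollary}

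\begin{proof}
The bigraded Lie algebra of $\cG$ is generated by $\fsl_2$ and highest weight vectors that lift the
$\e_{2n}$, $n\ge2$ \cite[\S\S20, 22]{hm}. So it agrees with $\fs$ in degrees $\le1$, and its radical has the
same abelianization as $\fu$. The quadratic relations of Corollary~\ref{cor:basic} hold in it. This is the
degree $2$ case of \cite[Thm.~25.1]{hm}, in which there is no room for higher order terms.

The proof of Theorem~\ref{thm:main} therefore reduces us to an automorphism $\exp D$, where $D$ kills the
logarithm of the Dehn twist. As in the proof of Theorem~\ref{thm:lie}, $D=\ad g+\sum_{d\ge1}D_d$. Let $\pi$
be the projection to $\fs$. The proof of Corollary~\ref{cor:extend} applies to $\pi\circ D_d$ and gives
$\pi\circ D_d=\ad\delta_d\circ\pi$. Hence $D$ preserves $\ker\pi$. The second assertion follows from
Theorem~\ref{thm:main}, because $\pi_1(\MTM)\ltimes\cI$ acts on $\cG$.
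\end{proof}

\section{Problems and Questions}

\subsection{Is the inertia condition needed?}

Corollary~\ref{cor:extend} and Proposition~\ref{prop:extension} make no use of $N$. They show that every
derivation of $\fs$ of positive degree extends to the torus with two punctures. Only the passage to the
nodal cubic needs the Dehn twist.

\begin{question}
Does every automorphism of $\cS$ take $\cI$ to a conjugate of itself?
\end{question}

We do not know the answer. The question is close to Enriquez's conjecture \cite{enriquez} on generators of
the elliptic Grothendieck--Teichm\"uller Lie algebra.

\subsection{The kernel of the monodromy representation}

If $\cG\to\cS$ is injective, as is asked in \cite[\S26]{hm}, then the second factor in
Corollary~\ref{cor:mem} is always trivial. This weaker statement may be more accessible.

\begin{question}
Must an automorphism of $\cG$ that preserves inertia and induces the identity of $\cS$ be the identity?
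\end{question}

\end{document}
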